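\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\ol}{\overline}
\newcommand{\ntop}{n_s^{\mathrm{top}}}

\title{Size and diameter of the set of slice discs of a knot}
\author{Claude}
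\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 57K40, 57K45}
\keywords{slice discs, 2-knots, local knotting, stabilization distance, $L^2$-Betti numbers}

\begin{document}

\begin{abstract}
Consider the slice discs of a fixed knot up to isotopy and connected sum with 2-knots. We show that every slice knot with nontrivial Alexander polynomial has infinitely many. This solves a problem of Miller and Powell for all such knots, and disproves a conjecture of Meier and Miller.

Next, we show that the set of slice discs is nevertheless always bounded. The generalized stabilization distance between two slice discs for a knot of bridge number $b$ is at most $b-1$. This answers a question of Meier and Miller, and is sharp for every $b$.

Finally, we prove that in the topological category the number of slice discs of any knot, modulo local knotting, is zero, one, or infinite.
\end{abstract}

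\maketitle

\section{Introduction}

A slice disc for a knot $K\subset S^3$ can always be changed by tying a 2-knot into it. This says nothing about $K$, so it is natural to study the set $\D(K)$ of slice discs modulo isotopy rel.\ boundary and connected sum with 2-knots. Miller and Powell~\cite{MP} denoted its cardinality by $n_s(K)$. They measured the difference between two discs by the \emph{generalized stabilization distance} $d_2$, the number of 1-handles that must be added to each to make them isotopic, when local knots may be added for free. They showed that $n_s$ and $d_2$ take arbitrarily large values as the knot varies. They also posed the problem of computing $n_s(K)$, or deciding whether it is finite, for a nontrivial knot~\cite[Problem~1.1]{MP}.

Write $\pi_K$ and $\pi_D$ for the groups of $K$ and of a slice disc $D$, and let
\[\iota_D\colon \pi_K\to\pi_D\]
be induced by inclusion. The kernel of $\iota_D$ is unaffected by local knotting. Meier and Miller~\cite{MM} used it to find the first knots with $n_s(K)=\infty$, among them $J\#-J$ for $J$ nontrivial, and certain satellite and hyperbolic knots. They conjectured that, in contrast, $\D(K)$ is finite for the stevedore knot $6_1$ and for the knots $\#^k9_{46}$~\cite[Section~1.1]{MM}.

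Our first result disproves this conjecture, and computes $n_s(K)$ for every slice knot whose Alexander polynomial $\Delta_K$ is nontrivial. Recall that $D$ is \emph{homotopy ribbon} if $\iota_D$ is surjective.

\begin{theoremalph}\label{thm:A}
Every slice knot $K$ with $\Delta_K\neq 1$ has $n_s(K)=\infty$.

More generally, let $D$ be a slice disc for a knot $K$ such that the image of $\iota_D$ is not cyclic. Then $K$ bounds infinitely many slice discs that all have the same kernel as $D$ and are pairwise distinct modulo local knotting, even topologically. Modulo local knotting, none of them is homotopy ribbon.
\end{theoremalph}

Meier and Miller also asked whether the kernel determines a slice disc topologically modulo local knotting, and whether every slice disc is homotopy ribbon modulo local knotting. By Theorem~\ref{thm:A}, both statements fail for every slice knot with $\Delta_K\neq1$.

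The proof is short. We tie a 2-knot into $D$ along a commutator coming from $\pi_K$, instead of along a meridian. We detect the change with a difference of two $L^2$-Betti numbers, from which the contribution of any local knot cancels. Satellite constructions of this kind, and the resulting amalgams over finite groups, go back to Gonz\'alez-Acu\~na and Montesinos~\cite{GM} and Kanenobu~\cite{Kan}.
\\

Since $\D(K)$ is usually infinite, one can ask how far apart its points are. The known lower bounds come from Alexander modules and their twisted versions~\cite{MP}, and from knot homology theories~\cite{JZ,Guth}. They give large distances only for increasingly complicated knots. Meier and Miller asked whether $d_2$ can be unbounded on the slice discs of a single knot. It cannot. Let $b(K)$ denote the bridge number.

\begin{theoremalph}\label{thm:B}
Any two slice discs $D_1$ and $D_2$ for a knot $K$ satisfy
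\[d_2(D_1,D_2)\leq b(K)-1.\]
\end{theoremalph}

No assumption is made on the discs. We hide a copy of each disc in a local knot on the other, and then exchange the two copies by a move that takes place in a collar of the boundary. The cost of this move is bounded using a tubing argument of Juh\'asz, M.~Miller and Zemke~\cite{JMZ}.

Theorems~\ref{thm:A} and~\ref{thm:B} together determine $(\D(K),d_2)$ for every nontrivial 2-bridge slice knot: it is countably infinite, and distinct points are at distance one. For other knots, there can be infinitely many discs at each of several scales. Let $\A_{\Q}(D)$ be the rational Alexander module of $D$. Its \emph{generating rank} is its minimal number of generators over $\Q[t^{\pm1}]$.

\begin{theoremalph}\label{thm:C}
Let $D$ be a homotopy ribbon disc for $K$, and let $r$ be the generating rank of $\A_{\Q}(D)$. For every $m$ with $1\leq m\leq r$, there are slice discs $D_1,D_2,\dots$ for $K$, all with the same kernel as $D$, such that $d_2(D_a,D_b)=m$ whenever $a\neq b$.
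\end{theoremalph}

The knot $\#^n6_1$ has bridge number $n+1$, and bounds a ribbon disc with rational Alexander module $(\Q[t^{\pm1}]/\langle 2t-1\rangle)^n$. So $\D(\#^n6_1)$ has diameter exactly $n$, and Theorem~\ref{thm:B} is sharp for every bridge number. Theorem~\ref{thm:C} also strengthens the two theorems of \cite{MP} on slice discs. Those give a pair of discs at distance exactly $m$, and a pair at distance at least $m$ with equal kernels on the Alexander module.
\\

It remains to understand the discs excluded from Theorem~\ref{thm:A}, those for which $\iota_D$ has cyclic image. Freedman showed that a knot with $\Delta_K=1$ bounds a locally flat disc $D_0$ whose exterior is a homotopy circle~\cite[Theorem~11.7B]{FQ}. Conway and Powell~\cite{CoP} showed that $D_0$ is the only disc for $K$ with group $\Z$. Our last result extends this to a topological converse of Theorem~\ref{thm:A}. Let $\ntop(K)$ be the analogue of $n_s(K)$ for locally flat discs, locally flat 2-knots, and topological isotopy.

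\begin{theoremalph}\label{thm:D}
Let $D$ be a locally flat slice disc for $K$ such that $\iota_D$ has cyclic image. Then $\Delta_K=1$, and $D$ is topologically isotopic rel.\ boundary to $D_0\#S$ for some locally flat 2-knot $S$. Consequently, every knot $K$ satisfies
\[\ntop(K)\in\{0,1,\infty\}.\]
\end{theoremalph}

The group $\pi_D$ is arbitrary here. It is not assumed to be good in the sense of Freedman, and indeed a proof has been announced that no group with a nonabelian free subgroup is good~\cite{OAI}. We instead use the perfectness of the commutator subgroup of $\pi_K$ to find a region of the disc exterior with fundamental group $\Z$. The argument combines the Milnor group method of~\cite{FT2,CFT} with a comparison of linear and exponential growth, in the spirit of~\cite{FT1,KQ}.

Our results do not compute $n_s(K)$ for all knots. They show that if it is finite, then $\Delta_K=1$ and all the slice discs of $K$ agree topologically modulo local knotting. We do not know whether this ever happens for a nontrivial knot.

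\begin{prob}
Decide whether every nontrivial slice knot with $\Delta_K=1$ bounds a slice disc $D$ such that $\iota_D$ has noncyclic image.
\end{prob}

\subsection*{Organization of the paper}
Section~\ref{sec:defs} contains the definitions and some standard facts. We prove Theorem~\ref{thm:A} in Section~\ref{sec:infinite}, Theorem~\ref{thm:B} in Section~\ref{sec:bound}, Theorem~\ref{thm:C} in Section~\ref{sec:equi}, and Theorem~\ref{thm:D} in Section~\ref{sec:top}.

\subsection*{Conventions}
Manifolds are oriented. They are smooth, as are their submanifolds, except in Section~\ref{sec:top} and where we say otherwise. Isotopies are ambient and fix the boundary. For a knot or connected surface $F$ in a sphere or ball, $X_F$ is the exterior, $\pi_F:=\pi_1(X_F)$, and $\varepsilon\colon\pi_F\to\Z$ is the abelianization. We fix a meridian $\mu\in\pi_F$, taken in $X_K$ when $\partial F=K$. The commutator subgroup of a group $G$ is $G'$, and $\Z_q:=\Z/q\Z$.

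\section{Slice discs modulo local knotting}\label{sec:defs}

\begin{defn}
Slice discs $D$ and $D'$ for $K$ are \emph{equivalent} if there are 2-knots $S$ and $S'$ such that $D\#S$ and $D'\#S'$ are isotopic. The set of equivalence classes is $\D(K)$.
\end{defn}

Connected sum is associative and commutative, so this is the equivalence relation generated by isotopy and local knotting.

A \emph{1-handle} on a surface $F\subset D^4$ is an embedded $D^2\times I$ that meets $F$ in $D^2\times\partial I$. \emph{Stabilization} along it replaces $D^2\times\partial I$ by $S^1\times I$. We always require that the orientation of $F$ extends over the new annulus.

\begin{defn}[\cite{MP}]
The \emph{generalized stabilization distance} $d_2(D,D')$ is the least $k$ for which there are 2-knots $S$ and $S'$ such that $D\#S$ and $D'\#S'$ become isotopic after $k$ stabilizations of each.
\end{defn}

Local knotting commutes with stabilization. Hence $d_2$ is well defined on pairs of elements of $\D(K)$, and vanishes only on the diagonal.

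The Seifert--van Kampen theorem describes the effect of both operations on the group. For a 2-knot $S$, and for a stabilization $F^+$ of $F$, we have
\begin{equation}\label{eqn:groups}
\pi_{F\#S}\cong\pi_F*_{\langle\mu\rangle}\pi_S
\qquad\text{and}\qquad
\pi_{F^+}\cong\pi_F/\langle\langle[g,\mu]\rangle\rangle,
\end{equation}
where $g\in\pi_F$ is represented by the core of the 1-handle. These isomorphisms respect the maps from $\pi_K$. Homotopic arcs in a 4-manifold are isotopic, and as a result the isotopy class of a stabilization depends only on the homotopy classes of the cores~\cite{Boyle}. A 1-handle is \emph{trivial} if its core represents $1$.

\begin{lem}\label{lem:alex}
Let $D$ be a locally flat slice disc for $K$. If $\iota_D$ has cyclic image, then $\Delta_K=1$ and $\pi_K'$ is perfect.
\end{lem}

\begin{proof}
The hypothesis says that $\iota_D(\pi_K')=1$, so the map of rational Alexander modules $\A_{\Q}(K)\to\A_{\Q}(D)$ is zero. The kernel of this map is its own annihilator under the nonsingular Blanchfield pairing~\cite[Theorem~4.4]{COT}. Therefore $\A_{\Q}(K)=0$ and $\Delta_K=1$. The integral Alexander module $\pi_K'/\pi_K''$ has a square presentation matrix with determinant $\Delta_K$, so it vanishes too.
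\end{proof}

\section{Infinitely many slice discs from $L^2$-Betti numbers}\label{sec:infinite}

Everything in this section applies equally to smooth and to locally flat discs.

\subsection{An invariant of discs modulo local knotting}

Let $\bb(G)$ be the first $L^2$-Betti number of a group $G$. We refer to \cite[Chapter~6]{Luck} for its basic properties. It is a nonnegative real number, at most the number of generators of $G$. It vanishes for cyclic groups. The zeroth $L^2$-Betti number is $1/|G|$, where $1/\infty=0$.

\begin{lem}\label{lem:amalgam}
Let $G=G_1*_CG_2$, where $G_1$ and $G_2$ are finitely generated, $G_1$ is infinite, and $C$ is a cyclic subgroup of both. Then
\[\bb(G)=\bb(G_1)+\bb(G_2)+\frac1{|C|}-\frac1{|G_2|}.\]
\end{lem}

\begin{proof}
With coefficients in the von Neumann algebra of $G$, we have the Mayer--Vietoris sequence
\[H_1(C)\to\bigoplus_iH_1(G_i)\to H_1(G)\to H_0(C)\to\bigoplus_iH_0(G_i)\to H_0(G)\to0.\]
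Von Neumann dimension is preserved by induction, so each term has the corresponding $L^2$-Betti number as its dimension. The first term has dimension zero, and the formula follows from additivity of dimension.
\end{proof}

\begin{defn}
For a slice disc $D$ for $K$, let $\ol\pi_D$ be the quotient of $\pi_D$ by the normal closure of $\iota_D(\pi_K')$. Define
\[\delta(D):=\bb(\pi_D)-\bb(\ol\pi_D).\]
\end{defn}

\begin{prop}\label{prop:delta}
The number $\delta(D)$ is unchanged by topological isotopy and by connected sum with locally flat 2-knots.
\end{prop}

\begin{proof}
Isotopy invariance is clear. By \eqref{eqn:groups}, we have $\pi_{D\#S}\cong\pi_D*_{\langle\mu\rangle}\pi_S$ and $\ol\pi_{D\#S}\cong\ol\pi_D*_{\langle\mu\rangle}\pi_S$. The meridian has infinite order in all these groups, since it generates their abelianization $\Z$. By Lemma~\ref{lem:amalgam}, both terms in the definition of $\delta$ increase by $\bb(\pi_S)$.
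\end{proof}

\subsection{Satellites along a loop}

\begin{cons}[Satellite surfaces]\label{cons:satellite}
Let $F$ be a slice disc, let $\eta$ be an embedded loop in the interior of $X_F$, and let $S$ be a 2-knot. The loop $\eta$ is unknotted in $D^4$, so
\[D^4\ssm\nu\eta\cong D^4\#(D^2\times S^2).\]
Identify $D^2\times S^2$ with a tubular neighborhood of $S$, and glue in $X_S$ in place of $\nu\eta$. The result is $D^4\#S^4\cong D^4$. It contains $F$ as a new slice disc for the same knot, which we call $F(\eta,S)$. The construction also makes sense when $F$ is a 2-knot in $S^4$.

Removing $\nu\eta$ does not change the fundamental group of $X_F$. So $\pi_{F(\eta,S)}$ is obtained from $\pi_F*\pi_S$ by identifying $\eta^{\pm1}$ with the meridian $\mu_S$ of $S$. Let $q$ be the order of $\eta$ in $\pi_F$. Put $H_q(S):=\pi_S/\langle\langle\mu_S^q\rangle\rangle$ if $q$ is finite, and $H_\infty(S):=\pi_S$. Abelianizing shows that $\mu_S$ has order exactly $q$ in $H_q(S)$. Hence
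\begin{equation}\label{eqn:satellite}
\pi_{F(\eta,S)}\cong\pi_F*_{\langle\eta\rangle}H_q(S).
\end{equation}
In particular, $\pi_F$ injects into $\pi_{F(\eta,S)}$.
\end{cons}

\begin{lem}\label{lem:increase}
For each $q\in\{2,3,\dots,\infty\}$ there are a 2-knot $S_q$ and a number $c_q>0$ such that
\[\bb(\pi_{F(\eta,S_q)})=\bb(\pi_F)+c_q\]
whenever $\eta$ has order $q$ in $\pi_F$.
\end{lem}

\begin{proof}
For any $S$, by \eqref{eqn:satellite} and Lemma~\ref{lem:amalgam}, the increase in $\bb$ is
\[\bb(H_q(S))+\frac1q-\frac1{|H_q(S)|}.\]
We must choose $S$ to make this positive.

For finite $q$, let $S_q$ be the spun trefoil. Its group is $\langle a,b\mid aba=bab\rangle$, with meridian $a$. The assignment
\[a\mapsto\begin{bmatrix}1&1\\0&1\end{bmatrix},\qquad b\mapsto\begin{bmatrix}1&0\\-1&1\end{bmatrix}\]
gives a homomorphism $H_q(S_q)\to\operatorname{SL}_2(\Z_q)$ with nonabelian image. So $|H_q(S_q)|>q$ and $c_q>0$.

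For $q=\infty$, we need a 2-knot whose group has $\bb>0$. The 2-twist spun trefoil $T$ has group $\Z_3\rtimes\Z$~\cite{Zeeman}. Let $\gamma$ represent an element of order three, and put $S_\infty:=T(\gamma,S_3)$. Then $c_\infty=\bb(\pi_{S_\infty})\geq c_3>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:alex}, it is enough to prove the second part. Since the image of $\iota_D$ is not cyclic, there is $y\in\pi_K'$ with $\iota_D(y)\neq1$. Let $q$ be the order of $\iota_D(y)$. Define $D_1:=D$ and $D_{k+1}:=D_k(\eta_k,S_q)$, where $\eta_k$ represents $\iota_{D_k}(y)$. Each $\pi_{D_k}$ injects into the next, compatibly with the maps from $\pi_K$. So every $\eta_k$ has order $q$, and every $D_k$ has the same kernel as $D$.

In $\ol\pi_{D_{k+1}}$ the element $\eta_k$ is trivial. It normally generates $H_q(S_q)$, so this whole factor dies, and $\ol\pi_{D_{k+1}}\cong\ol\pi_{D_k}$. Lemma~\ref{lem:increase} now gives
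\[\delta(D_{k+1})=\delta(D)+kc_q.\]
By Proposition~\ref{prop:delta}, the $D_k$ are pairwise inequivalent, even topologically.

If $E$ is a homotopy ribbon disc for $K$, then $\delta(E)\leq\bb(\pi_E)$ is at most the number of generators of $\pi_K$. After discarding finitely many of the $D_k$, none is equivalent to such a disc.
\end{proof}

\begin{remark}
The number $\delta(D)$ depends only on the homeomorphism type of the pair $(D^4,D)$. So our discs remain inequivalent if isotopies are allowed to move the boundary.
\end{remark}

\section{An upper bound on the generalized stabilization distance}\label{sec:bound}

For surfaces $A$ and $B$, write $AB$ for the result of stacking $A$ on top of $B$. Write $\ol A$ for the reflection of a concordance $A$ in the height coordinate. The following observation is used in~\cite{JMZ}, and we include its proof.

\begin{lem}\label{lem:tubes}
Let $C\subset S^3\times I$ be a concordance whose height function has $n$ saddles, $n$ local maxima, and no local minima. Let $J$ be its bottom knot. Then $\ol CC$ and $J\times I$ become isotopic after $n$ stabilizations of each.
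\end{lem}

\begin{proof}
Arrange that the saddles lie below the maxima. Reading upwards, $C$ attaches $n$ bands to $J$, and then caps off $n$ of the resulting components with disjoint discs. In $\ol CC$, the product of each of these discs with an interval is a 1-handle joining the disc to its reflection. After stabilizing along these 1-handles, the surface attaches the $n$ bands to $J$ and then removes them again. This is also the stabilization of $J\times I$ along the $n$ products of a band with an interval.
\end{proof}

\begin{cons}[Surfaces from planar diagrams]\label{cons:diagrams}
Let $\mathbb H:=\{(x,y)\in\R^2\mid y\leq0\}$. Regard $D^4$ as the one-point compactification of $\R^2\times\mathbb H$, with the point at infinity lying on $K$. We may suppose that $K$ follows the $x$-axis, except for a knotted arc $k\subset\R^2\times[-1,1]$. Starting from a minimal bridge presentation, we may also suppose that $x|_k$ is a Morse function with $n$ interior local maxima and $n$ interior local minima, where $n:=b(K)-1$.

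Every slice disc for $K$ can be isotoped to agree with $\{0\}\times\mathbb H$ except over the box $[-1,1]\times[-1,0]$. Reflection in the $x$-coordinate turns $K$ into $-K$, and a slice disc $D$ into a slice disc $-D$ for $-K$.

A \emph{diagram} is a finite collection of disjoint cooriented arcs in $\mathbb H$, or in a horizontal strip. Each endpoint lies either on the boundary or on the top edge of a box. A box is labelled by a slice disc for $K$ if the coorientation points to the right there, and by a slice disc for $-K$ if it points to the left.

A diagram determines a surface as follows. Start with the flat surface $\{0\}\times\mathbb H$. Over a neighborhood $\alpha\times[-1,1]$ of each arc $\alpha$, replace it by $\alpha\times k$. Over each box, insert the disc given by the label. Planar isotopies of a diagram induce isotopies of its surface. An arc with a box at each end lies in a disc that misses the rest of the diagram, so it contributes a local knot.
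\end{cons}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Consider a strip with one marked point on top, cooriented to the right, and three marked points $p_1,p_2,p_3$ on the bottom, cooriented right, left, right. Let $C_L$ be the surface of the diagram in which a semicircle joins $p_1$ to $p_2$, and a monotone arc joins $p_3$ to the top. Let $C_R$ be defined likewise, with the semicircle joining $p_2$ to $p_3$ and the monotone arc starting at $p_1$. Both are concordances, with $K$ on top and $J:=K\#-K\#K$ on the bottom.

The diagram of $C_R\ol{C_L}$ is a single zigzag arc, which can be straightened. Hence
\begin{equation}\label{eqn:zigzag}
C_R\ol{C_L}\text{ is isotopic to }K\times I.
\end{equation}

The critical points of the height function on $C_L$ all lie over the semicircle. There the height is $(\rho+x(s))\sin\vartheta$, where $s\in k$, $\vartheta\in[0,\pi]$, and $\rho>1$ is the radius. Each local maximum of $x|_k$ gives a local maximum of the height, and each local minimum gives a saddle. By Lemma~\ref{lem:tubes}, $\ol{C_L}C_L$ and $J\times I$ become isotopic after $n$ stabilizations of each.

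Now let $E$ be the slice disc for $J$ given by three boxes labelled $D_1$, $-D_1$, and $D_2$, in this order. The diagrams show that
\[C_RE=D_1\#S_1\qquad\text{and}\qquad C_LE=D_2\#S_2,\]
where $S_1$ is the union of $-D_1$ and $D_2$, and $S_2$ is the union of $D_1$ and $-D_1$. By \eqref{eqn:zigzag}, $C_LE$ is isotopic to $C_R(\ol{C_L}C_L)E$. By the previous paragraph, this disc and $C_R(J\times I)E=C_RE$ become isotopic after $n$ stabilizations of each. Therefore $d_2(D_1,D_2)\leq n=b(K)-1$.
\end{proof}

\begin{remark}
If $D_1$ and $D_2$ have group $\Z$, then so do $S_1$ and $S_2$. Thus if two such discs need $b(K)$ or more stabilizations to become smoothly isotopic, without local knotting, then there is a smoothly nontrivial 2-knot with group $\Z$.
\end{remark}

\section{Infinite equidistant families of slice discs}\label{sec:equi}

Following \cite{MP}, we obtain lower bounds from metabelian representations. A representation that extends over a common stabilization of two discs may be nonabelian on the local knots, over which we have no control. We remove their contribution by taking an alternating sum over four representations.

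\subsection{Construction of the discs}

\begin{cons}[Tubing in unknotted spheres]\label{cons:theta}
Let $D$ be a slice disc, let $m\geq1$, and let $\theta\in\Z[\pi_D]$. Write $\theta=\sum_j\epsilon_jg_j$ with $\epsilon_j=\pm1$ and $g_j\in\pi_D$. Add a split unlink of $m$ spheres next to $D$. The group of the complement becomes $\pi_D*\langle x_1,\dots,x_m\rangle$, where $x_i$ is a meridian of the $i$th sphere. Put
\[u_i:=\prod_jg_j(x_i\mu^{-1})^{\epsilon_j}g_j^{-1}.\]
Tube the $i$th sphere to $D$ along an arc representing $u_i$. We obtain a slice disc $D[\theta,m]$ for $K$, with group
\[\langle\pi_D,x_1,\dots,x_m\mid x_i=u_i\mu u_i^{-1}\text{ for }i=1,\dots,m\rangle.\]
Sending each $x_i$ to $\mu$ sends each $u_i$ to $1$, and defines a retraction onto $\pi_D$. So $D[\theta,m]$ has the same kernel as $D$.
\end{cons}

\begin{lem}\label{lem:upper}
For any $\theta,\theta'\in\Z[\pi_D]$ we have $d_2(D[\theta,m],D[\theta',m])\leq m$.
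\end{lem}

\begin{proof}
Stabilize $D[\theta,m]$ by joining each sphere to $D$ with a second tube, along a short arc representing $1$. Attach these short tubes first. They absorb the spheres into $D$, giving a disc isotopic to $D$, and they identify each $x_i$ with $\mu$. The original tubes are now 1-handles on $D$. Their cores represent the images of the $u_i$ in $\pi_D$, which are trivial. So we have obtained $D$ with $m$ trivial 1-handles, and this does not depend on $\theta$.
\end{proof}

\subsection{Crossed homomorphisms}

Let $V$ be a finite dimensional representation of $\pi_F$ over a field. Define the vector space
\[Z(F;V):=\{c\colon\pi_F\to V\mid c(gh)=c(g)+g\,c(h)\text{ for all }g,h,\text{ and }c(\mu)=0\}.\]

\begin{lem}\label{lem:crossed}\leavevmode
\begin{enumerate}
\item\label{item:sum} For a representation $V$ of $\pi_{F\#S}$, we have $Z(F\#S;V)=Z(F;V)\oplus Z(S;V)$.
\item\label{item:stab} Let $F^+$ be obtained from $F$ by $k$ stabilizations, and let $V$ be a representation of $\pi_{F^+}$. Then $Z(F^+;V)$ is a subspace of $Z(F;V)$ of codimension at most $k\dim(1-\mu)V$.
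\item\label{item:theta} Let $V$ be a representation of $\pi_D$, and let $\pi_{D[\theta,m]}$ act through the retraction. Then
\[\dim Z(D[\theta,m];V)=\dim Z(D;V)+m\dim\ker\big(1-(1-\mu)\theta\colon V\to V\big).\]
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from \eqref{eqn:groups}. For the second, the relation $g\mu=\mu g$ imposes the condition $(1-\mu)c(g)=0$, which has codimension at most $\dim(1-\mu)V$.

For the third, fix $c\in Z(D;V)$ and extend it to the free product by choosing $v_i:=c(x_i)$. The element $x_i\mu^{-1}$ acts trivially on $V$, and $c(x_i\mu^{-1})=v_i$. It follows that $c(u_i)=\theta v_i$, and then that $c(u_i\mu u_i^{-1})=(1-\mu)\theta v_i$. So $c$ respects the $i$th relation if and only if $v_i=(1-\mu)\theta v_i$.
\end{proof}

\subsection{Choice of examples and proof of Theorem~\ref{thm:C}}

Let $D$, $r$, and $m$ be as in Theorem~\ref{thm:C}. Choose a primitive irreducible polynomial $f\in\Z[t]$, with $f(0)\neq0$, that divides all $r$ invariant factors of $\A_{\Q}(D)$. A nonconstant integer polynomial has roots modulo infinitely many primes. So there is a prime $\ell$ and a nonzero root $\tau\in\F_\ell$ of $f$.

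For any $F$, let $\pi_F$ act on $\F_\ell$ by $g\mapsto\tau^{\varepsilon(g)}$, and abbreviate $Z(F;\F_\ell)$ to $Z(F)$. Restriction to the commutator subgroup identifies $Z(F)$ with $\operatorname{Hom}_{\Z[t^{\pm1}]}(\pi_F'/\pi_F'',\F_\ell)$, where $t$ acts by $\tau$. In a presentation of $\pi_D'/\pi_D''$ with $N$ generators, every minor of size $N-r+1$ is divisible by $f$. Hence
\[Z:=Z(D)\quad\text{satisfies}\quad\dim Z\geq r.\]
Since $t-1$ acts invertibly on $\pi_D'/\pi_D''$, we have $\tau\neq1$.

Each $z\in Z(F)$ gives an affine action of $\pi_F$ on $\F_\ell$, by $g\cdot s=\tau^{\varepsilon(g)}s+z(g)$. Let $p>\ell$ be a prime. Let $V_z$ be the resulting representation of $\pi_F$ on the space $V$ of functions $\F_\ell\to\F_p$ whose values sum to zero. We will use two elements of $\F_p[\pi_D]$.

First, $\mu$ acts on $V_z$ nontrivially, independently of $z$, and with order dividing $\ell-1$. Put $w:=\dim(1-\mu)V>0$. Choose $\kappa\in\F_p[\mu]$ with
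\[(1-\mu)\kappa=1-\frac1{\ell-1}\sum_{i=0}^{\ell-2}\mu^i.\]
The right hand side acts as a projection onto $(1-\mu)V$. So $1-(1-\mu)\kappa$ has $w$-dimensional kernel on every $V_z$.

Second, let $\chi$ be an element of the dual space $Z^*$. Evaluation defines a homomorphism $\pi_D'\to Z^*$. Its image is a subspace with trivial annihilator, so it is surjective. Choose $g_\chi\in\pi_D'$ with $z(g_\chi)=\chi(z)$ for all $z\in Z$, and put
\[e_\chi:=\frac1\ell\sum_{i=0}^{\ell-1}g_\chi^i.\]
In the affine action given by $z$, the element $g_\chi$ is translation by $\chi(z)$. So $e_\chi$ acts on $V_z$ as the identity if $\chi(z)=0$, and as zero otherwise.

Now choose distinct primes $p_{a,\chi}>\ell$, indexed by the positive integers $a$ and the finitely many $\chi\in Z^*$. By the Chinese remainder theorem, for each $b\geq1$ there is $\theta_b\in\Z[\pi_D]$ such that
\begin{align*}
\theta_b&\equiv0&&\text{modulo }\ell,\\
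\theta_b&\equiv\kappa e_\chi&&\text{modulo }p_{b,\chi},\text{ for all }\chi,\\
\theta_b&\equiv\kappa(1-e_\chi)&&\text{modulo }p_{a,\chi},\text{ for all }\chi\text{ and all }a<b.
\end{align*}
Define $D_b:=D[\theta_b,m]$.

By the first congruence and Lemma~\ref{lem:crossed}~\eqref{item:theta}, pulling back along the retraction identifies $Z$ with $Z(D_b)$. By the other two congruences and the same lemma, for $a<b$, $p=p_{a,\chi}$, and $z\in Z$ we have
\begin{equation}\label{eqn:difference}
\dim Z(D_a;V_z)-\dim Z(D_b;V_z)=
\begin{cases}mw&\text{if }\chi(z)=0,\\-mw&\text{if }\chi(z)\neq0.\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The discs $D_b$ have the same kernel as $D$, and $d_2(D_a,D_b)\leq m$ by Lemma~\ref{lem:upper}. Let $a<b$. Suppose for a contradiction that a surface $F$ is obtained from each of $D_a\#S_1$ and $D_b\#S_2$ by $k<m$ stabilizations.

By Lemma~\ref{lem:crossed}, for $i=1,2$ the space $Z(F)$ embeds in $Z\oplus Z(S_i)$ with codimension at most $k$. Write this embedding as $\zeta\mapsto(z(\zeta),y_i(\zeta))$. The first coordinate does not depend on $i$. Indeed, $D$ is homotopy ribbon, so an element of $Z$ is determined by its restriction to $\pi_K$.

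Since $k<\dim Z$, for $i=1,2$ there is $\zeta_i\in Z(F)$ with $y_i(\zeta_i)=0$ and $z(\zeta_i)\neq0$. A vector space is not the union of two proper subspaces, so some $\chi\in Z^*$ is nonzero on both $z(\zeta_1)$ and $z(\zeta_2)$. Rescale $\zeta_2$ so that $\chi(z(\zeta_1+\zeta_2))=0$.

Take $p=p_{a,\chi}$, and for $\zeta\in Z(F)$ define
\[h(\zeta):=\dim Z(D_a\#S_1;V_\zeta)-\dim Z(D_b\#S_2;V_\zeta).\]
By Lemma~\ref{lem:crossed}~\eqref{item:stab}, each of the two dimensions exceeds $\dim Z(F;V_\zeta)$ by between $0$ and $kw$. Hence $|h(\zeta)|\leq kw$. By Lemma~\ref{lem:crossed}~\eqref{item:sum} and \eqref{eqn:difference},
\[h(\zeta)=\pm mw+\dim Z(S_1;V_{y_1(\zeta)})-\dim Z(S_2;V_{y_2(\zeta)}),\]
where the sign is positive exactly when $\chi(z(\zeta))=0$. The term involving $S_i$ does not change when $\zeta_i$ is added to $\zeta$. So both of these terms cancel from the alternating sum, and we obtain
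\[4mw=h(0)-h(\zeta_1)-h(\zeta_2)+h(\zeta_1+\zeta_2)\leq4kw.\]
This contradicts $k<m$.
\end{proof}

\section{Topological slice discs with cyclic boundary image}\label{sec:top}

Throughout this section, $D$ is a locally flat slice disc for $K$ such that $\iota_D$ has cyclic image, and $X:=X_D$. By Lemma~\ref{lem:alex}, the group $\pi_K'$ is perfect. Fix $y_1,\dots,y_s\in\pi_K'$ that together with $\mu$ generate $\pi_K$. The conjugates $\mu^ay_j\mu^{-a}$, for $a\in\Z$, then generate $\pi_K'$. We smooth $X$ away from an interior point~\cite[Theorem~8.2]{FQ}, and apply transversality in this smooth structure.

Our aim is to kill $\pi_K'$ by embedded 2-handles in $X$. We first kill it in an open set whose fundamental group has cyclic image, and then improve the null-homotopies to embedded discs.

\subsection{Null-homotopies with cyclic image}

\begin{lem}\label{lem:nilpotent}
Let $N$ be a normal subgroup of a group $\Gamma$, and let $\phi\colon\pi_K\to\Gamma$ be a homomorphism that induces an isomorphism $\pi_K/\pi_K'\to\Gamma/N$. Suppose that $N$ is normally generated in $\Gamma$ by $m_1,\dots,m_c$, and that
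\[[m_i,gm_ig^{-1}]=1\quad\text{for all }i\text{ and all }g\in N.\]
Then $\phi(\pi_K')=1$.
\end{lem}

\begin{proof}
Put $t:=\phi(\mu)$. Let $A_{i,a}$ be the normal closure of $t^am_it^{-a}$ in $N$. These subgroups are abelian by hypothesis, and together they generate $N$. Let $N_R$ be the product of those with $|a|\leq R$. By Fitting's theorem, a product of $k$ abelian normal subgroups is nilpotent of class at most $k$. So $N_R$ is nilpotent of class at most $c(2R+1)$.

Let $P_R\leq\pi_K'$ be generated by the $\mu^ay_j\mu^{-a}$ with $|a|\leq R$. Since $\pi_K'$ is perfect, we can fix $R$ such that $y_j\in P_R'$ and $\phi(y_j)\in N_R$ for all $j$. Conjugating by powers of $\mu$ gives
\[P_Q\subseteq P_{Q+R}'\qquad\text{and}\qquad\phi(P_Q)\subseteq N_{Q+R}\qquad\text{for all }Q\geq0.\]
Therefore, for every $h$, the element $\phi(y_j)$ lies in the $h$th derived subgroup of $N_{(h+1)R}$. That subgroup lies in term $2^h$ of the lower central series, so it is trivial once $2^h>c(2(h+1)R+1)$. This holds for large $h$, and thus $\phi(y_j)=1$ for all $j$.
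\end{proof}

\begin{prop}\label{prop:open}
There is a connected open set $U\subseteq X$ containing $X_K$ such that $\pi_K'$ maps trivially to $\pi_1(U)$, and $\pi_1(U)\to\pi_1(X)$ has cyclic image.
\end{prop}

\begin{proof}
Represent the $y_j$ by disjoint curves $\gamma_j\subset X_K$. These bound generically immersed discs in $X$, with $c$ double points in total, say. A regular neighborhood of the union of $X_K$ and the discs is the image of a map $f\colon W\to X$. Here $W$ is obtained from $X_K\times I$ by attaching 2-handles along the $\gamma_j\times\{1\}$, so $\pi_1(W)\cong\Z$. We identify $X_K$ with $X_K\times\{0\}$.

The map $f$ is injective except for $c$ plumbings. That is, the 2-handles contain disjoint balls $B_i=d_i\times D^2$ and $B_i'=d_i'\times D^2$, where $d_i$ and $d_i'$ are subdiscs of the cores, and $f$ identifies $B_i$ with $B_i'$ by exchanging the factors. Let $\Sigma_i:=\{0\}\times D^2\subset B_i$.

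The kernel $N$ of $\pi_1(W\ssm\bigcup_i\Sigma_i)\to\pi_1(W)$ is normally generated by meridians $m_i$ of the $\Sigma_i$. By Lemma~\ref{lem:nilpotent}, the $\gamma_j$ become trivial when we impose the relations $[m_i,gm_ig^{-1}]=1$ for $g\in N$. Finitely many of these relations suffice. Each is imposed on the group of the complement by a finger move of $\Sigma_i$ into itself along an arc representing $g$; see \cite[Chapter~1]{FQ} and \cite{FT2}. By general position, we choose the arcs to be disjoint from each other and from all the balls $B_j'$.

Let $\nu_i$ be a closed regular neighborhood of the immersed disc obtained from $\Sigma_i$. The $\nu_i$ are disjoint from each other, from $X_K$, and from the $B_j'$. In particular $f$ embeds each $\nu_i$. Since the elements $g$ lie in $N$, the map $\pi_1(\nu_i)\to\pi_1(W)$ is trivial. Let $T_i:=\nu_i\cap\partial W$, a solid torus neighborhood of $\partial\Sigma_i$ in $d_i\times\partial D^2$. The plumbing identifies it with a solid torus $T_i'\subset\partial d_i'\times D^2$.

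The $\gamma_j$ have null-homotopies in $W\ssm\bigcup_i\nu_i$, with interiors disjoint from $\partial W$. By transversality, we may assume that they meet each $B_i'$ in finitely many sheets $d_i'\times\{v\}$. After a homotopy supported near $B_i'$, each $v$ is so close to $0$ that the boundary of its sheet lies in $T_i'$. Let $Q\subset W$ be the compact set consisting of $X_K$ and the null-homotopies, with the interiors of these sheets removed. Define
\[P:=f(Q)\cup\bigcup_if(\nu_i).\]
The boundary of a removed sheet is identified by $f$ with a parallel copy of $\partial\Sigma_i$ in $T_i$, which is null-homotopic in $\nu_i$. Hence every $\gamma_j$ is null-homotopic in $P$.

Let $\widehat X\to X$ be the cover corresponding to the cyclic group $\iota_D(\pi_K)$. We claim that it has a section over $P$. The map $\pi_K\to\pi_1(W)$ is onto, so $f$ has a lift $\widehat f\colon W\to\widehat X$. The set $Q$ meets $B_i'$ only in $T_i'$, and it is disjoint from $T_i$. So $f$ embeds $Q$, and $\widehat f$ gives a section over $f(Q)$. For the same reasons,
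\[f(Q)\cap f(\nu_i)=f(Q\cap T_i').\]
The cover is trivial over $f(\nu_i)$, and $T_i'$ is connected. So there is a section over $f(\nu_i)$ that agrees over $f(T_i')$ with the section given by $\widehat f|_{T_i'}$. These sections fit together, which proves the claim.

A section of a covering over a compact set extends over an open neighborhood. Let $U$ be the component of such a neighborhood of $P$ that contains $X_K$. Then the image of $\pi_1(U)$ lies in $\iota_D(\pi_K)$. The $\gamma_j$ are null-homotopic in $U$, and they normally generate $\pi_K'$.
\end{proof}

\subsection{Embedded 2-handles}

We use the language of capped gropes from \cite[Chapter~2]{FQ}. In a \emph{properly immersed} capped grope, the body is embedded, all surfaces and caps are framed as in the standard model, and the only double points are among the caps. We need the following case of a theorem of Cha and Powell, which rests on Freedman's work.

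\begin{thm}[{\cite[Theorem~3.4]{ChP}}]\label{thm:grope}
Let $G^c$ be a properly immersed capped grope of height two in a 4-manifold $M$, with attaching curves in $\partial M$. Its body need not be connected. Suppose that the meridian of every surface of the body is null-homotopic in the complement of the body. Suppose also that the image of $\pi_1(G^c)\to\pi_1(M)$ is cyclic, for every basepoint. Then there are disjoint locally flat discs in $M$ with the same framed boundary as $G^c$.
\end{thm}

The hypothesis in \cite{ChP} is that the image is a good group after the base surfaces are removed from $M$ and from a neighborhood of $G^c$. Our condition on meridians ensures that removing them does not change the image, and cyclic groups are good.

\begin{prop}\label{prop:handles}
There is a link in $X_K$ whose components represent $y_1,\dots,y_s$ up to conjugacy, and which bounds disjoint locally flat discs in $X$.
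\end{prop}

\begin{proof}
Write $X=(X_K\times[0,1])\cup X_1$, where the first piece is a collar of $X_K$ and the second is a copy of $X$. Let $U\subseteq X_1$ be given by Proposition~\ref{prop:open}.

Since $\pi_K'$ is perfect, each $y_j$ bounds a map to $X_K$ of a grope of height three whose tips represent elements of $\pi_K'$. Let $G$ be the disjoint union of these gropes. We take $G$ to be the model capped grope in $\R^3$ with an open subdisc removed from each cap, so that the tips are disjoint circles. The complex $G$ collapses to a graph, so its regular neighborhood $H\subset\R^3$ is a union of handlebodies. Our map is therefore homotopic to the restriction of an orientation preserving embedding $H\hookrightarrow X_K$. Fix a spin structure on $X$. By twisting the 1-handles of $H$, we arrange that it restricts to the spin structure that $H$ inherits from $\R^3$.

Push $G$ into the collar using a height function $G\to[0,1]$ that equals $0$ exactly on the attaching curves and $1$ exactly on the tips. Choose it to be less than $1/2$ on the first stage $G_1$, and greater than $1/2$ on the higher stages, apart from collars of the curves along which these meet $G_1$. The thickening $H\times I$ makes this an embedded framed grope.

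The tips bound generically immersed discs in $U$. By our choice of spin structure, the framings of these discs agree modulo two with the framings required by the model. We correct them by adding local double points. This gives a properly immersed capped grope of height three in $X$.

Let $M:=X\ssm\nu G_1$, and let $G^c\subset M$ be the capped grope of height two formed by the remaining stages and the caps. We check the hypotheses of Theorem~\ref{thm:grope}. First, $G^c$ deforms into $(X_K\times(1/2,1])\cup U$, and $M$ contains $(X_K\times(1/2,1])\cup X_1$. So $\pi_1(G^c)\to\pi_1(M)$ factors through $\pi_1(U)\to\pi_1(X_1)$, and has cyclic image.

Second, let $A$ be a surface in the body of $G^c$. It is attached to a curve $\alpha$ on a surface $\Sigma$ of the previous stage. Let $\beta\subset\Sigma$ be the dual curve. The normal circle bundle of $\Sigma$ over a parallel of $\beta$ is a torus that meets the body in a single point, which lies on $A$. So the meridian of $A$ is the commutator of a meridian of $\Sigma$ and a push-off of $\beta$. This push-off bounds a parallel copy of the capped grope attached to $\beta$, so it is null-homotopic in the complement of the body. Hence so is the meridian of $A$.

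Theorem~\ref{thm:grope} now gives disjoint, correctly framed, locally flat discs in $M$, attached to a symplectic basis of curves on $G_1$. Surgering $G_1$ along one disc from each dual pair gives the required discs.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

The last step is an $h$-cobordism argument. Compare \cite[Theorem~2.4]{RR}, where a similar argument is used for homology spheres, assuming that the $s$-cobordism theorem holds for the ambient fundamental group.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We have $\Delta_K=1$ by Lemma~\ref{lem:alex}, so $K$ bounds Freedman's disc $D_0$. Remove a small ball around an interior point of $D_0$ to obtain a concordance $C$, with $K$ on top and the unknot on the bottom. Its exterior $Y$ is a homotopy circle. The disc $\ol CD$ is a slice disc for the unknot, so it is the connected sum of the trivial disc with a locally flat 2-knot $S$. Thus
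\[C\ol CD=D_0\#S,\]
and the exterior of this disc is $Y\cup\ol Y\cup X$.

The discs of Proposition~\ref{prop:handles} have normal bundles~\cite[Section~9.3]{FQ}. Let $W\subset X$ be their union with a thin collar of $X_K$. Then $W$ is obtained from $X_K\times I$ by attaching 2-handles, and $\pi_1(W)\cong\Z$. Put $W':=Y\cup\ol Y\cup W$. This also has fundamental group $\Z$.

Regard $Y\times I$ as a cobordism rel.\ boundary from $X_K\times I$ to $Y\cup\ol Y$. Gluing on the product cobordism of $W$, we obtain a cobordism $V$ rel.\ boundary from $W$ to $W'$. It is homotopy equivalent to $Y\cup_{X_K}W$, so both ends include into $V$ by isomorphisms on $\pi_1\cong\Z$. By excision,
\[H_*(V,W;\Z[t^{\pm1}])\cong H_*(Y,X_K;\Z[t^{\pm1}]).\]
These groups vanish, because the infinite cyclic covers of $Y$ and of $X_K$ are both acyclic. By duality the same holds for $(V,W')$, so $V$ is an $h$-cobordism.

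The group $\Z$ is good and has trivial Whitehead group. So the topological $s$-cobordism theorem~\cite[Theorem~7.1A]{FQ} gives a homeomorphism $W\cong W'$ rel.\ boundary. Extend it by the identity over the rest of $X$, and then over the normal bundles of the two slice discs. We obtain a homeomorphism $(D^4,D)\to(D^4,D_0\#S)$ that is the identity on $S^3$. By the Alexander trick, it is isotopic to the identity rel.\ boundary. This proves the first assertion.

Finally, let $K$ be any knot with $\ntop(K)\neq0$. If $\iota_D$ has noncyclic image for some locally flat slice disc $D$, then $\ntop(K)=\infty$ by Section~\ref{sec:infinite}. Otherwise every locally flat slice disc for $K$ is equivalent to $D_0$, and $\ntop(K)=1$.
\end{proof}

\end{document}
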